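\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\hD}{\widehat{\mathcal D}}
\newcommand{\LL}{\mathfrak L}
\newcommand{\NN}{\mathfrak N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmma}[thm]{Lemma}
\newtheorem{ppsn}[thm]{Proposition}
\newtheorem{crlre}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Lie superalgebras of toroidal type]{Classification of Lie superalgebras of toroidal type: twisted full toroidal Lie algebras and superconformal algebras}
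\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lie superalgebras which contain the Lie algebra $\D$ of polynomial vector fields on an $n$-dimensional torus and have uniformly bounded multiplicities as $\D$-modules. We show that their brackets are automatically local. We deduce that the simple ones are exactly the twisted toroidal forms of certain simple linearly compact Lie superalgebras. We also show that, modulo its radical, every Lie algebra in this class is built from centreless twisted full toroidal Lie algebras, Witt algebras and finite-dimensional simple Lie algebras. For $n=1$ we obtain the classification of superconformal algebras conjectured by Kac and van de Leur.

\smallskip
\noindent\textbf{MSC:} Primary: 17B65; Secondary: 17B66, 17B67, 17B68, 17B70.

\noindent\textbf{KEY WORDS:} twisted full toroidal, superconformal algebra, Witt algebra, locality.
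\end{abstract}

\maketitle

\section{Introduction}

The symmetry algebras of conformal field theory are obtained by enlarging the Virasoro algebra. Adding currents gives the affine-Virasoro algebras, and adding odd fields gives the superconformal algebras. In several variables the Virasoro algebra is replaced by the Witt algebra $\D$ of vector fields on an $n$-dimensional torus. The accepted analogue of the affine-Virasoro algebra is then the twisted full toroidal Lie algebra $\widetilde\tau=LT\oplus\mathcal Z(\underline m)\oplus\D(\underline m)$, where $LT$ is a multiloop Lie torus \cite{ABFP}.

The irreducible integrable $\widetilde\tau$-modules with finite-dimensional weight spaces were classified by Eswara Rao and Jiang \cite{EJ} in the untwisted case, by Batra and Eswara Rao \cite{BE} at non-zero level, and by Pal and Eswara Rao \cite{PE} at level zero. Pal \cite{P} later removed integrability in the untwisted case. All these papers start from a given algebra. Behind them lies the question of which algebras there are. The adjoint representation of $\widetilde\tau$ has uniformly bounded multiplicities over the Witt algebra, just like the level zero modules of \cite{PE}. We say that a Lie superalgebra containing $\D$ is \emph{of toroidal type} if it shares this property, and we ask for all such superalgebras.

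For $n=1$ and simple superalgebras, this is the problem of classifying superconformal algebras. Kac and van de Leur \cite{KL} conjectured that they all belong to the series $W$, $S$ and $K$, and the exceptional algebra $CK_6$ was later added to the list \cite{ChK}. The classification is still treated as conjectural in \cite{MMZ}. The closest result known to us is the theorem of Fattori and Kac \cite{FK}, which classifies the finite simple Lie conformal superalgebras. It settles the problem under the additional assumption that the algebra is spanned by finitely many mutually local formal distributions. In several variables, the same assumption leads to the pseudoalgebras of Bakalov, D'Andrea and Kac \cite{BDK}. Without locality, simple graded Lie \emph{algebras} have been classified by Mathieu \cite{M2} for $n=1$, and by Iohara and Mathieu \cite{IM2} for arbitrary $n$ when all the multiplicities are equal to one.

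In this paper we solve the problem for every $n$, with no locality assumption. The simple Lie superalgebras of toroidal type turn out to be the twisted toroidal forms of the linearly compact superalgebras
\[
W(n|N),\quad S(n|N),\quad HO(n|n),\quad KO(n|n+1),\quad SKO(n|n+1;\beta),\quad SKO^{\sim}(n|n+1),
\]
together with $K(1|N)$, $E(1|6)$, $E(3|6)$, $E(3|8)$ and $E(4|4)$ in ranks $1,1,3,3$ and $4$. Among Lie algebras of toroidal type, a non-abelian minimal ideal of infinite dimension is a Witt algebra or a multiloop algebra. Thus the multiloop construction, which is the starting point of \cite{BE,PE}, is forced by the Witt symmetry alone. We now describe the contents of the paper.

Section \ref{Notation} collects the definitions and the two classification theorems on which we rely. These are due to Billig and Futorny \cite{BF} and to Kac \cite{K}. In Section \ref{Locality} we prove that every $\D$-equivariant bilinear map between bounded modules is local (Theorem \ref{Local}). This is the main new step. It builds on the differentiators of \cite{BF}. For $n=1$ and modules of the intermediate series, all such maps were listed by Iohara and Mathieu \cite{IM1}. In Section \ref{Formal} we explain how to recover a bounded module from its completion at a point together with a monodromy. We use this in Section \ref{Realization} to construct a family of simple superalgebras (Proposition \ref{Simple}). In Section \ref{Completion} we complete a minimal ideal to a linearly compact superalgebra, and in Section \ref{Classification} we identify the completion. The idea of passing to a linearly compact algebra comes from \cite{BDK,FK}, where it is applied to annihilation algebras. Section \ref{One} makes the answer explicit for $n=1$ (Theorem \ref{KvdL}). The last section contains the main theorem.

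For $n\geqslant2$ the simple algebras are described by a linearly compact superalgebra, an embedding of the formal Witt algebra and a monodromy. We do not decide when two such data give isomorphic algebras.

\section{Notations and Preliminaries}\label{Notation}

All vector spaces are complex, $\ii=\sqrt{-1}$, and $\Lambda(l)$ is the Grassmann algebra on $l$ generators. Ideals of superalgebras are $\ZZ/2\ZZ$-graded.

\subsection{Bounded Modules for the Witt Algebra}
Let $A=\CC[t_1^{\pm1},\dots,t_n^{\pm1}]$ be the coordinate ring of $T=(\CC^\times)^n$, and let $\mm$ be the ideal of the point $(1,\dots,1)$. Put $\D=\Der A$, $d_i=t_i\frac{\partial}{\partial t_i}$ and $d_u=\sum_iu_id_i$ for $u\in\CC^n$. The Lie algebra $\D$ is simple, and for $f\in A$ we have
\begin{equation}\label{Perfect}
4fd_i=[ft_i^{-1}d_i,\,t_id_i]-[ft_id_i,\,t_i^{-1}d_i].
\end{equation}

\begin{dfn}
A $\D$-module $M$ is \emph{bounded} if it is the direct sum of its generalized weight spaces $M_\mu$ $(\mu\in\CC^n)$ for $d_1,\dots,d_n$, the numbers $\dim M_\mu$ are bounded, and the weights lie in finitely many cosets of $\ZZ^n$.
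\end{dfn}

For a finite-dimensional $\mathfrak{gl}_n$-module $U$ and $\beta\in\CC^n$, the \emph{tensor module} $t^\beta A\otimes U$ is defined by
\begin{equation}\label{Tensor}
t^rd_i\,(t^\mu\otimes v)=t^{\mu+r}\otimes\Big(\mu_i+\sum_jr_jE_{ji}\Big)v .
\end{equation}
An irreducible bounded module is spanned by its weight vectors, so the following theorem applies to it.

\begin{thm}[\cite{M1} for $n=1$, \cite{BF}]\label{BF}
A non-trivial irreducible bounded $\D$-module embeds in a tensor module $t^\beta A\otimes U$, and every non-zero element of $\beta+\ZZ^n$ is one of its weights.
\end{thm}

It follows that every bounded module $M$ has finite length. If all its composition factors are trivial, then $\D$ acts trivially on $M$, since $\D$ is generated by elements of non-zero degree. The submodule $\D M$ has finite codimension, and $\D(\D M)=\D M$.

\subsection{Lie Superalgebras of Toroidal Type}
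\begin{dfn}
A Lie superalgebra $\LL$ is \emph{of toroidal type} (of rank $n$) if its even part contains $\D$ and $\LL$ is a bounded $\D$-module.
\end{dfn}

Let $\g$ be a finite-dimensional simple Lie algebra with commuting automorphisms $\sigma_1,\dots,\sigma_n$ of orders $m_1,\dots,m_n$. The multiloop algebra $L(\g,\sigma)=\bigoplus_{k\in\ZZ^n}\g_{\bar k}\otimes t^k$ is a module over $A(\underline m)=\CC[t_1^{\pm m_1},\dots,t_n^{\pm m_n}]$, and $\D(\underline m)=\Der A(\underline m)\cong\D$ acts on it. The algebra $L(\g,\sigma)\rtimes\D(\underline m)$ is the \emph{centreless twisted full toroidal Lie algebra}. It is of toroidal type, as is its extension $\widetilde\tau$.

Suppose that $\D$ acts by even derivations on a Lie superalgebra $\mathfrak K$, and put $P=\D\mathfrak K$. From $P=\D P$ and
\begin{equation}\label{Leibniz}
[s,Xp]=X[s,p]-[Xs,p]\qquad(X\in\D)
\end{equation}
we see that $P+[P,P]$ is an ideal of $\mathfrak K$. If $\D\subseteq\mathfrak K$, this is the ideal generated by $\D$.

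Superconformal algebras are often defined by means of an abstract grading. The next lemma shows that our definition covers this situation.

\begin{lmma}\label{Graded}
Let $\Gamma$ be an abelian group containing $\ZZ^n$ with finite index. Let $\LL=\bigoplus_{\gamma\in\Gamma}\LL_\gamma$ be a simple graded Lie superalgebra with $\dim\LL_\gamma$ bounded, whose even part contains $\D$ with $t^rd_i\in\LL_r$. Then $\LL$ is of toroidal type.
\end{lmma}

\begin{proof}
The coordinates of $\ZZ^n$ extend to homomorphisms $\Gamma\to\mathbb Q$, and these define derivations $\deg_i$ of $\LL$. The derivations $\deg_i-\ad d_i$ are locally finite and commute with each other and with $\D$. Their joint generalized eigenspaces $\LL^\lambda$ are bounded $\D$-modules. If $\D$ acts non-trivially on $\LL^\lambda$, then by Theorem \ref{BF} the space $\LL^\lambda\cap\LL_\gamma$ is non-zero for almost all $\gamma$ in some coset of $\ZZ^n$. This can happen for only finitely many $\lambda$. Since $\LL=P+[P,P]$ with $P=[\D,\LL]$, only finitely many $\LL^\lambda$ are non-zero.
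\end{proof}

\subsection{Linearly Compact Lie Superalgebras}
A linearly compact space is an inverse limit of finite-dimensional spaces. Its continuous dual is denoted by an asterisk. A linearly compact Lie superalgebra is called simple if it is non-abelian and has no closed ideals other than zero and itself. Put $\Lambda(k|l)=\CC[[y_1,\dots,y_k]]\otimes\Lambda(l)$ and $W(k|l)=\Der\Lambda(k|l)$.

We set $x_i=\log t_i$ and regard $\D$ as a dense subalgebra of
\[
\hD=\varprojlim\D/\mm^j\D=\Der\CC[[x_1,\dots,x_n]],\qquad d_i=\partial/\partial x_i .
\]
We shall use the following known facts.

\begin{itemize}
\item[(F1)] \cite{GS,CK1} The algebra $\hD$ is simple, and every proper open subalgebra of $\hD$ lies in $\mm\hD$. A continuous homomorphism $\hD\to W(n|0)$ whose image does not vanish at the origin is an isomorphism induced by a change of coordinates.
\item[(F2)] \cite{K} Every infinite-dimensional simple linearly compact Lie superalgebra $\cS$ belongs to one of the ten series $W$, $S$, $H$, $K$, $HO$, $SHO$, $KO$, $SKO$, $SHO^\sim$, $SKO^\sim$, or is one of $E(1|6)$, $E(3|6)$, $E(3|8)$, $E(4|4)$, $E(5|10)$. Here the symbols denote the simple (derived) algebras. In the last six series there are at least two even variables.
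\item[(F3)] \cite{K,CK1} The algebra $\cS=X(m|N)$ is a transitive subalgebra of $W(m|N)$ of growth $m$. That is, if $\cS_j$ is the space of its vector fields vanishing to order greater than $j$ at the origin, then $\dim\cS/\cS_j$ grows like $j^m$. Moreover $\Der\cS/\cS$ is finite-dimensional.
\item[(F4)] \cite{Gu,FK} A non-abelian minimal closed ideal of a linearly compact Lie superalgebra has the form $\cS\widehat\otimes\Lambda(k|l)$, with $\cS$ simple (possibly finite-dimensional). Its derivation algebra is $\big(\Der\cS\,\widehat\otimes\,\Lambda(k|l)\big)\rtimes W(k|l)$.
\end{itemize}

\section{Locality}\label{Locality}

In this section we show that the bracket of a Lie superalgebra of toroidal type is local.

The space $\D^{\otimes k}$ is a module over $A^{\otimes k}$, the coordinate ring of $T^k$. Let $\Phi$ be a linear map defined on $\D^{\otimes k}$. The \emph{support} of $\Phi$ is the zero set in $T^k$ of the largest ideal $\mathfrak a$ with $\Phi(\mathfrak a\D^{\otimes k})=0$. We write $p_X$ for the component of a point of $T^k$ which corresponds to the argument $X$. We call $\Phi$ \emph{local} if it is supported on the diagonal, where all the components agree. By the Nullstellensatz, this means that $\Phi$ vanishes on $I^c\D^{\otimes k}$ for some $c$, where $I$ is the ideal of the diagonal.

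The support of a sum lies in the union of the supports. If an expression depends on $X$ and $Y$ only through a local bilinear map, then it is supported in $\{p_X=p_Y\}$. The bracket of $\D$ is local, since it vanishes on $I^2\D^{\otimes2}$. Our maps will take values in spaces of operators, so all constants are independent of the vectors to which these operators are applied.

\begin{lmma}\label{Move}\
\begin{enumerate}
\item If $\Phi([X,Z],X_2,\dots,X_k)$ is local in its $k+1$ arguments, then $\Phi$ is local.
\item If $\Phi$ is local, then there is $c$ with the following property. Every value of $\Phi$ having one argument in $\mm^j\D$ is a sum of values having any other prescribed argument in $\mm^{j-c}\D$.
\end{enumerate}
\end{lmma}

\begin{proof}
(1) By \eqref{Perfect}, $\Phi$ is the composite of the given map with a map $\D^{\otimes k}\to\D^{\otimes(k+1)}$ which is $A$-linear in each of the arguments $X,X_2,\dots,X_k$.

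(2) In $A\otimes A$ we have $\mm\otimes A\subseteq A\otimes\mm+I$. Hence $\mm^j\otimes A\subseteq A\otimes\mm^{j-c}+I^c$.
\end{proof}

The next proposition is a form of the theorem on differentiators in \cite{BF}. We include a proof because we allow generalized weight spaces.

\begin{ppsn}\label{Product}
For a bounded module $M$, the map $X\otimes Y\mapsto XY\in\operatorname{End}M$ is local.
\end{ppsn}

\begin{proof}
By \eqref{Tensor}, on a tensor module the operator $(t^rd_i)(t^{s-r}d_j)$ is a polynomial of degree at most two in $r$, for fixed $s$. So the map vanishes on $I^3\D^{\otimes2}$. By Theorem \ref{BF}, the assertion holds for irreducible modules.

Now suppose that it holds for a submodule $M'$ and for $M/M'$. Then $XYZV\in\operatorname{End}M$ is supported in $\{p_X=p_Y\}\cup\{p_Z=p_V\}$. Consider
\[
\Psi=[X,Z][Y,V]=XZYV-ZXYV-XZVY+ZXVY .
\]
In each term interchange the two middle factors, at the cost of a commutator. For example, $XZYV=XYZV+X[Z,Y]V$. This shows that $\Psi$ is supported in the union of the sets $\{p_a=p_b\}$ with $a\in\{X,Z\}$ and $b\in\{Y,V\}$. It is also supported in $\{p_X=p_Z\}\cap\{p_Y=p_V\}$. Hence $\Psi$ is local, and we apply Lemma \ref{Move}(1) twice.
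\end{proof}

\begin{thm}\label{Local}
Let $M_1,M_2,M_3$ be bounded modules and let $B:M_1\otimes M_2\to M_3$ be a homomorphism of $\D$-modules. Then the map $X\otimes Y\mapsto B\circ(X\otimes Y)$ is local.
\end{thm}

\begin{proof}
By equivariance,
\[
B(X\otimes Y)+B(Y\otimes X)=XY\,B-B(XY\otimes1)-B(1\otimes XY).
\]
The right side is local by Proposition \ref{Product}. Composing with $Z\otimes1$, we find that
\[
B(XZ\otimes Y)+B(YZ\otimes X)
\]
is supported in $\{p_X=p_Y\}$. The second summand is supported in $\{p_Y=p_Z\}$, again by Proposition \ref{Product}. So the first summand is supported in $\{p_X=p_Y\}\cup\{p_Y=p_Z\}$. But it is also supported in $\{p_X=p_Z\}$, and therefore it is local. The same then holds for $B(ZX\otimes Y)$, and hence for $B([X,Z]\otimes Y)$. Now apply Lemma \ref{Move}(1).
\end{proof}

From now on we write $Xv=[X,v]$ for $X\in\D$ and $v\in\LL$. The following consequence is proved in the same way as Dong's lemma for vertex algebras.

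\begin{crlre}\label{Dong}
Let $\LL$ be of toroidal type and $\ell\geqslant1$. The expressions
\[
w=[X_1v_1,[X_2v_2,\dots,[X_{\ell-1}v_{\ell-1},X_\ell v_\ell]\dots]]\qquad\text{and}\qquad X_0w,
\]
viewed as maps from tensor powers of $\D$ to $\operatorname{Hom}(\LL^{\otimes\ell},\LL)$, are local.
\end{crlre}

\begin{proof}
By induction on $\ell$, the support of $w$ lies in $\{p_{X_2}=\dots=p_{X_\ell}\}$. By the Jacobi identity, $w$ is a sum of terms each containing a bracket $[X_1v_1,X_iv_i]$. By Theorem \ref{Local}, such a term is supported in $\{p_{X_1}=p_{X_i}\}$. So $w$ is local. Likewise $X_0w$ is a sum of terms each containing some $X_0X_iv_i$, and Proposition \ref{Product} applies.
\end{proof}

\section{Formal Modules and Monodromy}\label{Formal}

In this section we compare bounded modules with modules over $\hD$. The first lemma is the finiteness of the $A$-cover from \cite{BF}, with the same proof.

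\begin{lmma}\label{Cover}
Let $M$ be a bounded module. There are $X_1,\dots,X_N\in\{d_1,\dots,d_n\}$ and generalized weight vectors $v_1,\dots,v_N$ such that
\[
(\mm^j\D)M=\sum_{a=1}^N(\mm^jX_a)v_a\qquad\text{for all }j\geqslant0 .
\]
In particular, $(\mm^j\D)M$ has codimension $O(j^n)$ in $M$.
\end{lmma}

\begin{proof}
The maps $A\to M$ of the form $f\mapsto(fX)v$ span an $A$-module, where $A$ acts on $X$. It suffices to show that this module is finitely generated. Let $c$ be an exponent given by Proposition \ref{Product}, and let $v\in M_\mu$ with $|\operatorname{Re}\mu_i|>c$. Write $v=d_iv'$ with $v'\in M_\mu$. Then
\[
\sum_{q=0}^c(-1)^q\binom cq\,(ft_i^{\pm q}X)(t_i^{\mp q}d_i)v'=0\qquad(f\in A).
\]
For one choice of sign, this expresses the map attached to $v$ through maps attached to vectors with smaller $|\operatorname{Re}\mu_i|$ and the same other coordinates. So the vectors with $|\operatorname{Re}\mu_i|\leqslant c$ for all $i$ suffice, and they span a finite-dimensional space.
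\end{proof}

A \emph{formal module} is a linearly compact space $\cM$ with a continuous action of $\hD$. Thus every element of $\cM^*$ is killed by $\mm^j\hD$ for large $j$. We say that $\cM$ is \emph{of finite type} if $\cM^*$ is finitely generated over $H=\CC[d_1,\dots,d_n]$. The \emph{rank} of $\cM$ is then the rank of this $H$-module.

\begin{lmma}\label{Rank}
A formal module of finite type and rank zero is finite-dimensional and trivial.
\end{lmma}

\begin{proof}
The annihilator of $\cM^*$ in $H$ is non-zero and is stable under $\mathfrak{gl}_n=\operatorname{span}\{x_id_j\}$. So it contains all homogeneous polynomials of some degree, and $\cM$ is finite-dimensional. Now use the simplicity of $\hD$.
\end{proof}

\begin{dfn}
A \emph{monodromy} on a formal module $\cM$ consists of a subgroup $\Pi\subseteq\ZZ^n$ of finite index and a homomorphism $u\mapsto\sigma_u$ from $\Pi$ to the group of continuous automorphisms of the $\hD$-module $\cM$. We require each $\sigma_u$ to satisfy a non-zero polynomial equation. We put
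\[
\cM(\sigma)=\{s\in\cM\mid\dim Hs<\infty,\ \exp(2\pi\ii\,d_u)s=\sigma_us\ \text{ for all }u\in\Pi\}.
\]
\end{dfn}

For $\cM=\hD$ and trivial $\sigma$ we get the Witt algebra
\[
\D_\Pi=\operatorname{span}\{t^rd_i\mid r\in\mathbb Q^n,\ r\cdot\Pi\subseteq\ZZ\}\supseteq\D
\]
of a finite covering of $T$. It acts on every $\cM(\sigma)$. A linear change of the coordinates $x_i$ turns $\Pi$ into $\ZZ^n$ and $\D_\Pi$ into $\D$.

For the rest of this section let $\Pi=\ZZ^n$. Write $\sigma_{e_i}=\exp(2\pi\ii L_i)$, where $L_i$ is a polynomial in $\sigma_{e_i}$ and the eigenvalues of $L_i$ have real part in $[0,1)$. Put $D_i=d_i-L_i$. Then
\begin{equation}\label{Eigen}
\cM(\sigma)=\bigoplus_{r\in\ZZ^n}\cM_r,\qquad\cM_r=\{s\mid D_is=r_is\ \text{for all }i\}=(\cM^*/\mathfrak n_r\cM^*)^*.
\end{equation}
Here $\CC[D]=\CC[D_1,\dots,D_n]$ acts on $\cM^*$ by transposition, and $\mathfrak n_r$ is its maximal ideal at $r$. The algebra of operators generated by the $d_i$ and $L_i$ is finite over both $H$ and $\CC[D]$. So we may use either ring to test finite type, and to test whether the rank is zero.

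\begin{lmma}\label{Dense}
If $\cM$ is of finite type, then $\cM(\sigma)$ is a bounded $\D$-module, and its closure contains $\hD\cM$.
\end{lmma}

\begin{proof}
Boundedness follows from \eqref{Eigen}. The closure of $\cM(\sigma)$ is a $\hD$-submodule whose annihilator is $\bigcap_r\mathfrak n_r\cM^*$. This is a torsion module, because $\ZZ^n$ is Zariski dense in $\CC^n$. Now apply Lemma \ref{Rank} to the quotient of $\cM$ by the closure.
\end{proof}

\begin{ppsn}\label{Recover}
Let $\cM$ be a formal module with a monodromy, and let $M\subseteq\cM(\sigma)$ be a bounded $\D$-submodule which is dense in $\cM$. Then $\cM$ is of finite type, and $\D\,\cM(\sigma)\subseteq M$.
\end{ppsn}

\begin{proof}
Take $X_a$ and $v_a$ as in Lemma \ref{Cover}. Each $v_a$ lies in some $\cM_{r_a}$, so $(t^{r-r_a}X_a)v_a\in\cM_r$. For $\rho\in\cM^*$, the functional $f\mapsto\rho((fX_a)v_a)$ kills a power of $\mm$. Hence
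\[
\rho_a(r)=\rho\big((t^{r-r_a}X_a)v_a\big)
\]
is a polynomial in $r$. The map $\rho\mapsto(\rho_1,\dots,\rho_N)$ is a homomorphism $\cM^*\to\CC[r_1,\dots,r_n]^N$ of $\CC[D]$-modules, with $D_i$ acting as $r_i$ on the right. Its kernel consists of functionals vanishing on $\D M$. This kernel is finite-dimensional, since $M$ is dense and $\D M$ has finite codimension in $M$. So $\cM^*$ is finitely generated.

By generic freeness, the induced map $\cM^*/\mathfrak n_r\cM^*\to\CC^N$ is injective for all $r$ outside a proper Zariski closed set. For such $r\in\ZZ^n$, the vectors $(t^{r-r_a}X_a)v_a$ span $\cM_r$. Therefore the weights of the bounded module $\cM(\sigma)/M$ are not Zariski dense. By Theorem \ref{BF}, this module is trivial.
\end{proof}

Let $\cT$ be a linearly compact Lie superalgebra which is a formal module, with $\hD$ acting by even derivations. We shall always assume that a monodromy on $\cT$ acts by automorphisms of the superalgebra. Then $\cT(\sigma)$ is a subalgebra of $\cT$, and it has the ideal
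\[
\cT\langle\sigma\rangle=P+[P,P],\qquad P=\D\,\cT(\sigma).
\]
If $\cT$ is of finite type, this ideal has finite codimension in $\cT(\sigma)$.

\section{An Explicit Realization}\label{Realization}

In this section we construct the simple Lie superalgebras of toroidal type.

\begin{lmma}\label{List}
Let $\cS=X(m|N)$ be as in \textup{(F2)}, and suppose that its even part contains $\hD$ as a closed subalgebra. Then $m\geqslant n$. If $m=n$, then $\cS$ is of finite type and is one of
\begin{equation}\label{Types}
\begin{gathered}
W(n|N),\qquad S(n|N)\ \ (N\geqslant1,\ \text{and }N\geqslant2\text{ if }n=1),\\
HO(n|n),\quad KO(n|n+1),\quad SKO(n|n+1;\beta),\quad SKO^\sim(n|n+1)\quad(n\geqslant2),\\
K(1|N),\ E(1|6)\ \ (n=1),\qquad E(3|6),\ E(3|8)\ \ (n=3),\qquad E(4|4)\ \ (n=4).
\end{gathered}
\end{equation}
If moreover $\cS$ is a Lie algebra, then $\cS=\hD$.
\end{lmma}

\begin{proof}
If $\hD$ were contained in $\cS_0$, it would act trivially on all the finite-dimensional spaces $\cS/\cS_j$, and hence on $\cS$. This is impossible. By (F1) we get $\hD\cap\cS_0\subseteq\mm\hD$. So the commuting even vector fields $d_1,\dots,d_n$ are linearly independent at the origin, and $m\geqslant n$.

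Let $m=n$. In suitable coordinates the $d_i$ are the partial derivatives in the even variables. Then $W(n|N)^*$ is a free $H$-module of finite rank, and $\cS^*$ is a quotient of it.

Restrict even vector fields to the underlying even formal disc, by setting the odd variables equal to zero. By (F1), this maps $\hD$ onto $W(n|0)$. So the even part of $\cS$ preserves no volume form or symplectic form on this disc, and no contact structure when $n\geqslant3$. This excludes $S(n|0)$, the series $H$, $SHO$ and $SHO^\sim$, the algebras $K(n|N)$ with $n\geqslant3$, and $E(5|10)$. What remains is \eqref{Types}. If $N=0$, the restriction map is injective, so $\cS=\hD$.
\end{proof}

\begin{dfn}\label{Datum}
A \emph{toroidal datum} consists of a superalgebra $\cS$ from \eqref{Types}, a closed embedding of $\hD$ in its even part, and a monodromy $(\Pi,\sigma)$ given by automorphisms of $\cS$ which fix $\hD$ pointwise.
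\end{dfn}

\begin{ppsn}\label{Simple}
For every toroidal datum, $\cS\langle\sigma\rangle$ is a simple Lie superalgebra of toroidal type.
\end{ppsn}

\begin{proof}
The algebra $\cS\langle\sigma\rangle$ is the ideal of $\cS(\sigma)$ generated by $\D$. As $\D_\Pi$ is simple, it is also the ideal generated by $\D_\Pi$. So we may assume that $\Pi=\ZZ^n$. By Lemmas \ref{List} and \ref{Dense}, the module $\cS(\sigma)$ is bounded, and its closure contains $[\hD,\cS]$. Hence the closure of $P=[\D,\cS(\sigma)]$ contains $[\hD,[\hD,\cS]]$, and so it contains $[\hD,\cS]$. By \eqref{Leibniz}, the closure of $P+[P,P]$ is then a non-zero ideal of $\cS$. Thus $\cS\langle\sigma\rangle$ is dense in $\cS$.

Let $\mathfrak J$ be a non-zero ideal of $\cS\langle\sigma\rangle$. Its closure is an ideal of $\cS$, so $\mathfrak J$ is dense. Proposition \ref{Recover} gives $P\subseteq\mathfrak J$, and therefore $\mathfrak J=\cS\langle\sigma\rangle$.
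\end{proof}

\begin{rmk}
The algebra $W(n|N)$ with trivial monodromy gives $\Der(A\otimes\Lambda(N))$. The even parts of $E(3|6)$, $E(3|8)$ and $E(4|4)$ contain $W(3|0)$, $W(3|0)$ and $W(4|0)$ respectively \cite{K}. They give exceptional simple superalgebras on tori of dimension three and four, which play the role that $CK_6$ plays on the circle.
\end{rmk}

\section{Completion of a Minimal Ideal}\label{Completion}

Throughout this section $\LL$ is a Lie superalgebra of toroidal type, and $\NN$ is a non-abelian minimal ideal of $\LL$ with $\D\NN\neq0$. The case $\NN=\LL$ is allowed. Put
\[
\LL_{(j)}=(\mm^j\D)\LL,\qquad\NN_{(j)}=(\mm^j\D)\NN,\qquad U_j=[\LL_{(j)},\NN].
\]
By \eqref{Perfect} we have $\mm^j\D\subseteq\LL_{(j)}$, and so $\NN_{(j)}\subseteq U_j$. By Lemma \ref{Cover}, the codimension of $U_j$ in $\NN$ is $O(j^n)$.

\begin{lmma}\label{Estimate}
There is a constant $c$ such that $[\LL,U_j]\subseteq U_{j-c}$ for all $j\geqslant c$. Moreover $\bigcap_jU_j=0$.
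\end{lmma}

\begin{proof}
The letter $c$ will denote various constants independent of $j$. Call an element $Xv$ with $X\in\D$ and $v\in\LL$ a \emph{letter}. We say that it has order $j$ if $X\in\mm^j\D$. A \emph{word} is an iterated bracket of letters as in Corollary \ref{Dong}, with $v_\ell\in\NN$. Let $N_j^\ell$ be the span of the words of length at most $\ell$ having a letter of order $j$. By Corollary \ref{Dong} and Lemma \ref{Move}(2), the vanishing at $\mm$ can be moved to $X_1$, or to $X_0$. So for fixed $\ell$,
\begin{equation}\label{Words}
N_j^\ell\subseteq U_{j-c},\qquad\D N_j^\ell\subseteq\NN_{(j-c)} .
\end{equation}

Put $P=\D\NN$ and $Q=\D\LL$. By \eqref{Leibniz}, both $[\LL,P]$ and $[Q,\NN]$ lie in $P+[Q,P]$. Hence $P+[Q,P]$ is a non-zero ideal of $\LL$, and it equals $\NN$. It follows that $\NN=N_0^2$ and $U_j\subseteq N_j^3$.

Let $Xv$ be a letter of order $j$. By \eqref{Perfect}, it is a sum of terms $X'Yv-YX'v$ with $X'\in\mm^j\D$. Apply Proposition \ref{Product} and Lemma \ref{Move}(2) to the terms $YX'v$. We find that
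\begin{equation}\label{Double}
Xv\ \text{ is a sum of terms }\ X'Yv\ \text{ with }X'\in\mm^{j-c}\D\text{ and }Y\in\D .
\end{equation}
For $s\in\LL$ we have $[s,X'Yv]=X'[s,Yv]-[X's,Yv]$. This is a letter of order $j-c$, plus a bracket of two letters of which the first has order $j-c$. By the Jacobi identity, any Lie monomial in letters is a combination of words ending with a prescribed one of its letters. We conclude that $[\LL,N_j^3]\subseteq N_{j-c}^4$. The first assertion now follows from \eqref{Words}.

Consequently $\bigcap_jU_j$ is an ideal of $\LL$. If it were equal to $\NN$, then \eqref{Words} and \eqref{Double} would give $P=(\mm^j\D)P$ for all $j$. But $P=\D P$ has a non-trivial irreducible quotient, which embeds in a tensor module $F$. Since $(\mm^j\D)F\subseteq\mm^{j-1}F$ and $\bigcap_j\mm^jF=0$, this is impossible.
\end{proof}

By Lemma \ref{Estimate}, the completion $\widehat\NN=\varprojlim\NN/U_j$ is a linearly compact Lie superalgebra containing $\NN$ as a dense subalgebra. The subspaces $\{s\in\LL\mid[s,\NN]\subseteq U_j\}$ contain $\LL_{(j)}$ and satisfy the same estimate as the $U_j$. They define a linearly compact completion $\widehat\LL$ of $\LL$, which acts continuously on $\widehat\NN$. In particular $\widehat\NN$ is a formal module.

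For $u\in\ZZ^n$, the operator $\sigma_u=\exp(2\pi\ii\ad d_u)$ is an automorphism of $\LL$ which fixes $\D$ pointwise. It satisfies a polynomial equation because $\LL$ is bounded. It preserves $\NN$ and each $U_j$. So these operators extend to a monodromy on $\widehat\NN$, and $\NN\subseteq\widehat\NN(\sigma)$. By Proposition \ref{Recover}, $\widehat\NN$ is of finite type.

\begin{thm}\label{Embed}
There are a maximal proper closed $\LL$-submodule $\mathfrak M$ of $\widehat\NN$ and a subgroup $\Pi\subseteq\ZZ^n$ of finite index with the following properties. The subgroup $\Pi$ stabilizes $\mathfrak M$, and $\NN$ embeds densely in $\cT=\widehat\NN/\mathfrak M$. For the induced monodromy $(\Pi,\sigma)$ on $\cT$,
\[
\cT\langle\sigma\rangle\subseteq\NN\subseteq\cT(\sigma).
\]
\end{thm}

\begin{proof}
A closed $\LL$-submodule of $\widehat\NN$ is an ideal, since $\NN$ is dense. If it is proper, then it meets $\NN$ trivially, by the minimality of $\NN$. So $\NN$ embeds in the quotient. In particular the quotient is non-abelian, and it has positive rank by Lemma \ref{Rank}.

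Choose a non-zero quotient of least rank, with dual $R$. The dual $R'\subseteq R$ of any further non-zero quotient has the same rank as $R$. By Lemma \ref{Rank}, $R'$ contains the non-zero space $\hD R$. So the intersection of all such $R'$ is non-zero, and its annihilator $\mathfrak M$ is maximal.

Let $\mathfrak M_1,\dots,\mathfrak M_q$ be distinct maximal closed submodules. Any two of them have sum $\widehat\NN$, and each quotient $\widehat\NN/\mathfrak M_i$ is the closure of its derived algebra. By the Chinese remainder theorem, $\widehat\NN$ maps onto $\prod_i\widehat\NN/\mathfrak M_i$. Hence $q$ is at most the rank of $\widehat\NN$. The $\sigma_u$ permute the maximal closed submodules, so the stabilizer $\Pi$ of $\mathfrak M$ has finite index in $\ZZ^n$.

Now put $\cT'=\prod_{u\in\ZZ^n/\Pi}\widehat\NN/\sigma_u\mathfrak M$. It carries a monodromy defined on all of $\ZZ^n$, which permutes the factors transitively. Proposition \ref{Recover} gives $\D\,\cT'(\sigma)\subseteq\NN\subseteq\cT'(\sigma)$. The equations $\sigma_us=\exp(2\pi\ii\,d_u)s$ determine all the components of $s\in\cT'(\sigma)$ from its component in $\cT$. The only conditions on that component are the equations with $u\in\Pi$. So the projection $\cT'(\sigma)\to\cT(\sigma)$ is an isomorphism, and the theorem follows.
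\end{proof}

\section{Classification of Minimal Ideals}\label{Classification}

We keep the notation of the previous section and determine $\cT$.

\begin{thm}\label{Dichotomy}
One of the following holds, for some $l\geqslant0$.
\begin{enumerate}
\item $\cT\cong\g\otimes\Lambda(l)\otimes\CC[[x_1,\dots,x_n]]$, where $\g$ is a finite-dimensional simple Lie superalgebra and $d_i$ acts as $\partial/\partial x_i$.
\item $\cT\cong\cS\otimes\Lambda(l)$, where $\cS$ is one of the algebras \eqref{Types}, and $\hD$ acts on the quotient $\cS$ through an embedding $\hD\subseteq\cS$.
\end{enumerate}
\end{thm}

\begin{proof}
The algebra $\cT$ is a non-abelian minimal closed ideal of $\widehat\LL\ltimes\cT$. By (F4), $\cT=\cS\widehat\otimes\Lambda(k|l)$ with $\cS$ simple, and $\hD$ acts by derivations on $\Lambda(k|l)$. The space $\cT^d$ of vectors killed by all the $d_i$ is dual to $\cT^*/\sum_id_i\cT^*$. It is finite-dimensional because $\cT$ is of finite type, and it is non-zero because $\cT$ has positive rank.

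Suppose first that $\hD$ does not preserve the maximal ideal of $\Lambda(k|l)$. By (F1), the $d_i$ act on $\Lambda(k|l)$ as commuting even vector fields which are independent at the origin. So there are even elements $x_i$ of the maximal ideal with $d_jx_i=\delta_{ij}$. Taylor's formula gives
\[
\cT=\cT^d\,\widehat\otimes\,\CC[[x_1,\dots,x_n]],\qquad\cT^d\cong\cT\Big/\sum_ix_i\cT\cong\cS\widehat\otimes\Lambda(k-n|l).
\]
Hence $k=n$ and $\cS$ is finite-dimensional. This is case (1).

Suppose now that $\hD$ preserves the maximal ideal. Then it acts trivially on the quotients of $\Lambda(k|l)$ by the powers of this ideal, and so on $\Lambda(k|l)$ itself. Thus $\cT^d$ is a non-zero torsion-free $\CC[[y_1,\dots,y_k]]$-module of finite dimension, which forces $k=0$.

Now $\hD$ embeds in $\Der\cS\otimes\Lambda(l)$. The kernel of the projection to $\Der\cS$ is nilpotent, so $\hD$ embeds in $\Der\cS$. In particular $\cS$ is infinite-dimensional, and by (F3) the image of $\hD$ lies in $\cS$. Write $\cS=X(m|N)$. By Lemma \ref{List}, it remains to show that $m\leqslant n$.

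Let $\overline U_j$ be the closure of the image of $U_j$ in $\cS$. These subspaces have codimension $O(j^n)$ and satisfy $[\cS,\overline U_j]\subseteq\overline U_{j-c}$. The open subalgebra $\cS_0$ contains some $\overline U_{j_0}$. By transitivity,
\[
\cS_{j+1}=\{s\in\cS_j\mid[s,\cS]\subseteq\cS_j\}.
\]
By induction, $\cS_j\supseteq\overline U_{j_0+cj}$. So $\dim\cS/\cS_j=O(j^n)$, and $m\leqslant n$ by (F3).
\end{proof}

\begin{crlre}\label{CorSimple}
Every simple Lie superalgebra $\LL$ of toroidal type is isomorphic to $\cS\langle\sigma\rangle$ for some toroidal datum.
\end{crlre}

\begin{proof}
Take $\NN=\LL$. Closed ideals of $\cT$ are $\LL$-submodules, so $\cT$ is simple. Hence case (2) of Theorem \ref{Dichotomy} holds with $l=0$. The monodromy fixes the dense subalgebra $\D$ of $\hD$, so we have a toroidal datum. By Theorem \ref{Embed}, $\cT\langle\sigma\rangle$ is a non-zero ideal of $\LL$.
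\end{proof}

\begin{crlre}\label{CorLie}
Let $\LL$ be a Lie algebra of toroidal type, and let $\NN$ be a non-abelian minimal ideal whose centralizer in $\LL$ is zero. Then one of the following holds.
\begin{enumerate}
\item $\NN$ is a multiloop algebra $L(\g,\sigma')$, and $\LL\cong L(\g,\sigma')\rtimes\D'$. Here $\D'\subseteq\D(\underline m)$ is the Witt algebra of a subgroup of finite index in $m_1\ZZ\oplus\dots\oplus m_n\ZZ$.
\item $\LL=\NN$ is isomorphic to the Witt algebra $\D$.
\end{enumerate}
\end{crlre}

\begin{proof}
We have $\D\NN\neq0$ and $\LL\subseteq\Der\NN$. Since $\cT$ is purely even, $l=0$ in Theorem \ref{Dichotomy}.

In case (2) of that theorem, $\cT=\hD$ by Lemma \ref{List}, and $\sigma$ is trivial. So $\NN=\D_\Pi\cong\D$. All derivations of the Witt algebra are inner, and hence $\LL=\NN$.

In case (1) we have $\cT=\g\otimes\CC[[x_1,\dots,x_n]]$. By (F1), $\hD$ acts on the centroid $\CC[[x_1,\dots,x_n]]$ in the standard way. Each $\sigma_u$ commutes with the $d_i$, so it preserves $\g=\cT^d$ and fixes the $x_i$. Thus $\cT(\sigma)$ consists of the $\g$-valued exponential polynomials satisfying
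\[
s(x+2\pi\ii u)=\sigma_us(x)\qquad(u\in\Pi).
\]

The Zariski closure of $\sigma(\Pi)$ in $\Aut\g$ is a commutative algebraic group. It is the product of its identity component and a finite group. So we can write $\sigma_u=\sigma'_u\exp(2\pi\ii L_u)$, where $\sigma'$ is a homomorphism to the finite factor and $L$ is a linear map from $\CC^n$ to the Lie algebra of the closure. The map $s(x)\mapsto\exp(L_x)s(x)$ is an isomorphism $\cT(\sigma')\to\cT(\sigma)$. Choosing a basis of $\Pi$, we identify $\cT(\sigma')$ with a multiloop algebra $L(\g,\sigma')$. Its centroid $A(\underline m)$ is spanned by the $t^r$ with $r\cdot\Pi\subseteq\ZZ$, so that $\D(\underline m)=\D_\Pi$.

The multiloop algebra is an \'etale form of $\g\otimes A(\underline m)$, so its ideals correspond to the ideals of $A(\underline m)$. No proper non-zero ideal of $A(\underline m)$ is $\D$-stable. Hence $\cT\langle\sigma\rangle=\cT(\sigma)$, and $\NN\cong L(\g,\sigma')$.

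By \cite{Pi}, $\Der L(\g,\sigma')=L(\g,\sigma')\rtimes\D(\underline m)$. So $\LL=L(\g,\sigma')\rtimes\D'$ for a subalgebra $\D'$ with $\D\subseteq\D'\subseteq\D_\Pi$. As a $\D$-module, $\D_\Pi$ is a finite direct sum of irreducible tensor modules $t^\beta\D$ with disjoint sets of weights. Thus $\D'$ is a sum of some of them. The classes $\beta$ which occur are closed under addition, so they form a subgroup.
\end{proof}

\section{Superconformal Algebras}\label{One}

In this section $n=1$, and we write $d=d_1$. The list \eqref{Types} reduces to $W(1|N)$, $S(1|N)$, $K(1|N)$ and $E(1|6)$. We realize these algebras in their standard coordinates $x,\xi_1,\dots,\xi_N$, and we regard $W(1|1)$ as $K(1|2)$.

For an automorphism $g$ which fixes $x$ and is linear in the $\xi_j$, let $\cS[g]$ be the algebra of vector fields in $\cS$ whose coefficients are exponential polynomials in $x$, and on which the translation $x\mapsto x+2\pi\ii$ acts as $g$. With $t=e^x$, the known superconformal algebras \cite{KL,ChK,MMZ} are the derived algebras of the following.
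\begin{itemize}
\item $W(1|N)[1]=\Der\big(\CC[t^{\pm1}]\otimes\Lambda(N)\big)$.
\item $S(1|N)[g_\gamma]$, where $N\geqslant2$, $\gamma\in\CC$ and $g_\gamma=\operatorname{diag}(e^{2\pi\ii\gamma},1,\dots,1)$. This is the family of divergence-free algebras depending on the parameter $\gamma$.
\item $K(1|N)[1]$, and $K(1|N)[\varepsilon]$ for a reflection $\varepsilon\in O_N$. These are the contact algebras of Ramond, Neveu--Schwarz and twisted type.
\item $E(1|6)[1]=CK_6$.
\end{itemize}
In each case the derived algebra is simple and has finite codimension.

We need two further facts. First, $[\partial_x,\cS]=\cS$, because $\cS$ is the annihilation algebra of a Lie conformal superalgebra \cite{FK}. Second, by \cite{CK2}, $\Aut\cS$ is the semidirect product of a pro-unipotent group and a reductive group $G$, described as follows.
\begin{itemize}
\item $G=\CC^\times\times GL_N$ for $W(1|N)$ with $N\neq1$, and for $S(1|N)$ with $N\geqslant3$.
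\item $G=\CC^\times\cdot O_N$ for $K(1|N)$, and $G=\CC^\times\cdot SO_6$ for $E(1|6)$.
\item For $S(1|2)$, the group $G$ is connected, and a maximal torus acts by rescaling $x,\xi_1,\xi_2$.
\end{itemize}
In the first two cases $G$ acts by linear changes of the coordinates.

\begin{thm}\label{KvdL}
Let $\LL$ be a simple $\ZZ$-graded Lie superalgebra with uniformly bounded homogeneous components, which contains the centreless Virasoro algebra as a graded subalgebra with its standard grading up to a non-zero multiple. Then $\LL\cong\cS\langle\sigma\rangle$, where $\cS$ is one of $W(1|N)$, $S(1|N)$, $K(1|N)$ and $E(1|6)$. If $\ad d$ is diagonalizable, then $\LL$ is one of the known superconformal algebras listed above.
\end{thm}

\begin{proof}
The first assertion follows from Lemma \ref{Graded} and Corollary \ref{CorSimple}. For the second, rescale $d$ so that $\Pi=\ZZ$. The monodromy is then a single diagonalizable automorphism $\sigma$ which fixes $d$. The algebra $\cS(\sigma)$ depends only on the pair $(d,\sigma)$, and $\LL$ is a simple ideal of finite codimension in it. An infinite-dimensional algebra has at most one such ideal. So it suffices to show that $\cS(\sigma)$ is isomorphic to one of the listed algebras $\cS[g]$.

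Conjugate $\sigma$ into $G$, and into the maximal torus if $\cS=S(1|2)$. The element $d$ has a non-zero component along $\partial_x$, by the proof of Lemma \ref{List}. As $\sigma$ fixes $d$, it fixes $x$. So $\sigma$ acts on the $\xi_j$ by a diagonalizable element of $GL_N$, $O_N$ or $SO_6$, according to the type of $\cS$.

Use the principal grading of $\cS$, in which $\deg\xi_j=1$, while $\deg x=1$ for $W$ and $S$, and $\deg x=2$ for $K$ and $E$. After applying a grading automorphism we have $d=\partial_x+y$, where $y$ is $\sigma$-fixed and has components of non-negative degree only. Since $\ad\partial_x$ is surjective and $\sigma$ is diagonalizable, the lowest component of $y$ equals $[\partial_x,z]$ for a $\sigma$-fixed element $z$ of positive degree. The automorphism $\exp(\ad z)$ commutes with $\sigma$ and removes this component. Iterating, we conjugate $d$ to $\partial_x$ without changing $\sigma$. Thus $\cS(\sigma)\cong\cS[\sigma]$.

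Finally, write $\sigma=g\exp(2\pi\ii\ad X)$. Here $X$ is a diagonalizable element of the subalgebra $\mathfrak{gl}_N$, $\mathfrak{sl}_N$, $\mathfrak{so}_N$ or $\mathfrak{so}_6$ of $\cS$, and $X$ commutes with $g$. We may take $g=1$ for $W$ and $E$, $g=g_\gamma$ for $S$ (after a linear change of the $\xi_j$), and $g=1$ or a reflection for $K$. Since $X$ commutes with $\partial_x$, the algebra $\cS[\sigma]$ is also the algebra attached to the pair $(\partial_x-X,g)$. By the previous paragraph, it is isomorphic to $\cS[g]$.
\end{proof}

\section{The Final Theorem}\label{Final}

We can now collect our results.

\begin{thm}\label{Main}
Let $n\geqslant1$.
\begin{enumerate}
\item The simple Lie superalgebras of toroidal type of rank $n$ are exactly the algebras $\cS\langle\sigma\rangle$ attached to toroidal data, where $\cS$ runs over the list \eqref{Types}.
\item Let $\NN$ be a non-abelian minimal ideal of infinite dimension in a Lie superalgebra of toroidal type. Then $\cT\langle\sigma\rangle\subseteq\NN\subseteq\cT(\sigma)$, where $\cT$ is as in Theorem \ref{Dichotomy} and $\sigma$ is a monodromy on $\cT$.
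\item Let $\LL$ be a Lie algebra of toroidal type. Then $\LL$ has a largest solvable ideal, and the quotient by this ideal is a subdirect product of finitely many algebras. Each of them is a finite-dimensional simple Lie algebra, the Witt algebra, or an algebra $L(\g,\sigma')\rtimes\D'$ as in Corollary \ref{CorLie}. The last one is the centreless twisted full toroidal Lie algebra, except that $\D(\underline m)$ may be replaced by the Witt algebra of a sublattice of finite index.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Proposition \ref{Simple} together with Corollary \ref{CorSimple}. A trivial bounded module is finite-dimensional, so part (2) follows from Theorems \ref{Embed} and \ref{Dichotomy}.

For part (3), note that the ideals of $\LL$ are submodules of a $\D$-module of finite length. So there is a largest solvable ideal. It meets the simple algebra $\D$ trivially, and we may assume that it is zero. The minimal ideals $\NN_1,\dots,\NN_q$ of $\LL$ are then non-abelian. Their centralizers $C_i$ have zero intersection, so $\LL$ is a subdirect product of the algebras $\LL/C_i$. In $\LL/C_i$ the image of $\NN_i$ is a minimal ideal with zero centralizer.

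If $\D\NN_i\neq0$, then $\LL/C_i$ is of toroidal type, and Corollary \ref{CorLie} applies. If $\D\NN_i=0$, then $\NN_i$ and $\LL/C_i\subseteq\Der\NN_i$ are finite-dimensional. In that case $\LL/C_i$ is semisimple with a unique minimal ideal, and hence it is simple.
\end{proof}

\begin{thebibliography}{ABFP}

\bibitem[ABFP]{ABFP} B. Allison, S. Berman, J. Faulkner and A. Pianzola, \emph{Multiloop realization of extended affine Lie algebras and Lie tori}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem[BDK]{BDK} B. Bakalov, A. D'Andrea and V. G. Kac, \emph{Theory of finite pseudoalgebras}, Adv. Math. 162 (2001).

\bibitem[BE]{BE} P. Batra and S. Eswara Rao, \emph{On integrable modules for the twisted full toroidal Lie algebra}, arXiv:1509.02759.

\bibitem[BF]{BF} Y. Billig and V. Futorny, \emph{Classification of irreducible representations of Lie algebra of vector fields on a torus}, J. Reine Angew. Math. 720 (2016).

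\bibitem[CK1]{CK1} N. Cantarini and V. G. Kac, \emph{Infinite-dimensional primitive linearly compact Lie superalgebras}, Adv. Math. 207 (2006).

\bibitem[CK2]{CK2} N. Cantarini and V. G. Kac, \emph{Automorphisms and forms of simple infinite-dimensional linearly compact Lie superalgebras}, Int. J. Geom. Methods Mod. Phys. 3 (2006).

\bibitem[ChK]{ChK} S.-J. Cheng and V. G. Kac, \emph{A new $N=6$ superconformal algebra}, Comm. Math. Phys. 186 (1997).

\bibitem[EJ]{EJ} S. Eswara Rao and C. Jiang, \emph{Classification of irreducible integrable representations for the full toroidal Lie algebras}, J. Pure Appl. Algebra 200 (2005).

\bibitem[FK]{FK} D. Fattori and V. G. Kac, \emph{Classification of finite simple Lie conformal superalgebras}, J. Algebra 258 (2002).

\bibitem[Gu]{Gu} V. Guillemin, \emph{A Jordan--H\"older decomposition for a certain class of infinite dimensional Lie algebras}, J. Differential Geometry 2 (1968).

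\bibitem[GS]{GS} V. Guillemin and S. Sternberg, \emph{An algebraic model of transitive differential geometry}, Bull. Amer. Math. Soc. 70 (1964).

\bibitem[IM1]{IM1} K. Iohara and O. Mathieu, \emph{A global version of Grozman's theorem}, Math. Z. 274 (2013).

\bibitem[IM2]{IM2} K. Iohara and O. Mathieu, \emph{Classification of simple Lie algebras on a lattice}, Proc. London Math. Soc. 106 (2013).

\bibitem[K]{K} V. G. Kac, \emph{Classification of infinite-dimensional simple linearly compact Lie superalgebras}, Adv. Math. 139 (1998).

\bibitem[KL]{KL} V. G. Kac and J. W. van de Leur, \emph{On classification of superconformal algebras}, in: Strings '88, World Scientific, 1989.

\bibitem[MMZ]{MMZ} C. Mart\'inez, O. Mathieu and E. Zelmanov, \emph{Cuspidal modules over superconformal algebras of rank $\geqslant1$}, arXiv:2505.20974.

\bibitem[M1]{M1} O. Mathieu, \emph{Classification of Harish-Chandra modules over the Virasoro Lie algebra}, Invent. Math. 107 (1992).

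\bibitem[M2]{M2} O. Mathieu, \emph{Classification of simple graded Lie algebras of finite growth}, Invent. Math. 108 (1992).

\bibitem[P]{P} S. Pal, \emph{Classification of irreducible Harish-Chandra modules over full toroidal Lie algebras and higher-dimensional Virasoro algebras}, arXiv:2203.06148.

\bibitem[PE]{PE} S. Pal and S. Eswara Rao, \emph{Classification of level zero irreducible integrable modules for twisted full toroidal Lie algebras}, arXiv:2009.09479.

\bibitem[Pi]{Pi} A. Pianzola, \emph{Derivations of certain algebras defined by \'etale descent}, Math. Z. 264 (2010).

\end{thebibliography}

\end{document}
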